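\documentclass[twoside,centertags]{amsart}

\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\To}{\longrightarrow}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Free}{\operatorname{Free}}

\begin{document}

\title{Finite quotients of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable homotopy classes that can be set equal to zero in a finite connective associative ring spectrum. At a given prime, the only obstruction for a non-unit is Hopf invariant one. If the ring is to survive rationally, the only obstruction in positive degrees is the complex $e$-invariant.
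\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An element of a commutative ring can always be set equal to zero by passing to a quotient. For a class $\alpha\in\pi_k\Sph$, the obvious candidate for the quotient is the cone $\Sph/\alpha$, but this is seldom a ring. The spectrum $\Sph/2$ has no unital multiplication, and $\Sph/p$ is never $A_\infty$, see \cite{toda} and \cite[Example 3.3]{ang}. Mahowald conjectured that the cone of a non-zero class is never an $A_\infty$-ring \cite{bha}.

Burklund disproved this conjecture \cite{bur}. He showed that $\Sph/8$ is $A_\infty$, and so is $\Sph/\beta^q$ whenever $q\geq 2$, $\beta$ has even degree, and $\Sph/\beta$ has a unital multiplication. His theorems apply to powers. For an arbitrary class there is a universal ring $T(\alpha)$ in which $\alpha=0$ \cite{mah,ab}, but it has infinitely many cells. So the question behind Mahowald's conjecture has remained open: which classes can be killed multiplicatively by attaching finitely many cells to the sphere? We have not seen it in print in this exact form. To our knowledge it was not known which classes act as zero on some finite spectrum, nor whether a finite connective $A_\infty$-ring can have $\pi_0=\FF_p$.

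We answer this question for every class. The ring $T(\alpha)$ has skeleta
$$J_m(\alpha)=\Sph\cup_\alpha e^{k+1}\cup e^{2(k+1)}\cup\dots\cup e^{m(k+1)},$$
the first of which is the cone. We prove that some $J_m(\alpha)$, $m\geq1$, is an $A_\infty$-ring if and only if either $k>0$ and the complex $e$-invariant of $\alpha$ vanishes, or $k=0$ and $\alpha\not\equiv2\bmod 4$ (Theorem \ref{skeleta}). We also prove that a $p$-local non-unit vanishes in some non-zero finite connective $p$-local $A_\infty$-ring if and only if it is not of Hopf invariant one (Theorem \ref{hopf}). The exceptions are therefore the $p$-local unit multiples of $2,\eta,\nu,\sigma$ at $p=2$, and of $\alpha_1$ at odd primes.

Our filtration of $T(\alpha)$ resembles the cork filtration of Muro and Tonks \cite{mt}. They record a homotopy unit as a nullary symbol, called a cork, which carries a length and is erased at length zero. They then filter by the number of corks, and each step attaches cubes along their negative faces. We use corks to record a null-homotopy of $\alpha$, so that erasing a cork multiplies by $\alpha$. The stages of the resulting filtration are the $J_m(\alpha)$. For Muro and Tonks every step is a homotopy equivalence. Here it is not, but erasing $j$ corks costs at least $j$ in Adams filtration. Hence only boundedly many steps can obstruct a string of corks from being a central homotopy class. A suitable long string is central, and we divide by it.

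Several ideas are borrowed. Combining a vanishing line with the Leibniz rule is the method of the periodicity theorem of Hopkins and Smith \cite{hs}, which Randal-Williams has adapted to homological stability \cite{rw}. Burklund introduced the use of deformations of the category of spectra to build quotient rings \cite{bur}. Free graded algebras serve as universal examples in \cite{gkrw} and, for quotients, in \cite{wil}.

\section{Rings}

We work with $\infty$-categories. Our \emph{monoidal categories} are presentable and stable, and their tensor products preserve colimits in each variable. Monoidal functors preserve colimits. An \emph{algebra} is a unital $A_\infty$-algebra, and a \emph{ring} is an algebra in spectra. A ring is \emph{finite} if its underlying spectrum is.

A class $\alpha\in\pi_k\Sph$ \emph{kills} a spectrum $X$ if $\alpha\otimes X\colon\Sigma^kX\to X$ is null. It kills a ring $A$ precisely when it maps to zero in $\pi_kA$.

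Let $\Lambda$ be an algebra in a symmetric monoidal category $\mathcal C$. The $\Lambda$-bimodules form a monoidal category with unit $\Lambda$, and the forgetful functor to $\mathcal C$ is lax monoidal. The \emph{centre} $Z(\Lambda)\in\mathcal C$ is the object of bimodule endomorphisms of $\Lambda$. It is an $E_2$-algebra, and evaluation at the unit is an algebra map $Z(\Lambda)\to\Lambda$ \cite[\S5.3.1]{ha}. This map has a section if $\Lambda$ is an $E_2$-algebra. Thus, for a ring $\Lambda$ and an $E_2$-ring $F$, tensoring endomorphisms gives a map
\begin{equation}\label{centres}
Z(\Lambda)\otimes F\To Z(\Lambda\otimes F)
\end{equation}
over $\Lambda\otimes F$.

The associahedra and their degeneracies yield an obstruction theory for algebra structures on a cone. We need the following consequence of the version in \cite[\S3]{wil}, compare \cite[Proposition 2.4]{bur}.

\begin{thm}\label{obstruction}
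Let $v\colon X\to\one$ be a map in a monoidal category. If
$$[\Sigma^{2r-3}X^{\otimes r},\one/v]=0,\qquad r\geq2,$$
then $\one/v$ is an algebra whose unit is the projection $\one\to\one/v$.
\end{thm}

Burklund's theorem on quotients by powers assumes a braiding. Bimodules do not have one, so we use the next result instead.

\begin{prop}\label{fourth}
Let $w\colon\Sigma^e\one\to\one$ be a map in a monoidal category $\mathcal D$, with $e$ even. Then $\one/w^4$ is an algebra whose unit is the projection.
\end{prop}

\begin{proof}
Let $R$ be the free $E_2$-algebra in graded spectra on a class $u$ of degree $e$ and grading $1$. Graded left $R$-modules form a monoidal category. The endomorphisms of the unit of $\mathcal D$ form an $E_2$-ring, so $w$ defines an $E_2$-map $\bigoplus_mR_m\to\End(\one)$. Forgetting the grading and extending scalars, we get a monoidal functor from graded $R$-modules to $\mathcal D$ that takes $u$ to $w$ \cite[\S4.8.5]{ha}. It is therefore enough to treat $R/u^4$.

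The spectrum $R_m$ is a Thom spectrum of rank $em$ over the classifying space of the braid group $B_m$. It is oriented because $e$ is even, and multiplication by $u$ corresponds in homology to adding a strand. Homological stability for braid groups says that
$$H_i(B_m,B_{m-1};\ZZ)=0,\qquad 2i<m,$$
see \cite{arn} or \cite[Part III]{clm}. Hence $(R/u)_m$ has no homotopy in degrees below $em+m/2$.

For $v=u^4$, the $r^{\text{th}}$ group in Theorem \ref{obstruction} is $\pi_{4er+2r-3}$ of $(R/u^4)_{4r}$. This spectrum is an iterated extension of the spectra $\Sigma^{ei}(R/u)_{4r-i}$, $0\leq i\leq3$. None of them has homotopy in degrees below $4er+2r-3/2$, so the group is zero.
\end{proof}

\section{Adams filtration}

Fix a prime $p$, and let $E$ be $MU_{(p)}$ or $H\FF_p$. We write $\Sph_E$ for the $p$-local sphere in the first case and for the $p$-complete sphere in the second. For a finite $p$-local spectrum $X$, consider the decreasing filtration
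$$\Gamma(X)^w=\Tot\,\tau_{\geq w}(X\otimes E^{\otimes\bullet+1}),\q{}\quad w\in\ZZ.$$
The functor $\Gamma$ is lax symmetric monoidal. Let $\mathcal S$ be the symmetric monoidal category of modules over $\one=\Gamma(\Sph_{(p)})$. This is the filtered model \cite{gikr} for synthetic spectra \cite{pst}.

Given $Q\in\mathcal S$, put $\pi_{k,s}Q=\pi_kQ^{k+s}$. This functor is corepresented by an invertible object $S^{k,s}$. We have
$$S^{k,s}\otimes S^{k',s'}=S^{k+k',s+s'},\qquad\Sigma S^{k,s}=S^{k+1,s-1},$$
and the symmetry of $S^{k,s}\otimes S^{k,s}$ is $(-1)^k$. The colimit of the filtration is a symmetric monoidal functor $Q\mapsto|Q|$ from $\mathcal S$ to $\Sph_E$-modules, called \emph{realization}, and $|\Gamma(X)|=X\otimes\Sph_E$. We use two standard facts, see \cite{gikr,lev,bhs}.
\begin{enumerate}
\item The filtration $\Gamma(X)$ is complete, and
$$\pi_k\bigl(\Gamma(X)^w/\Gamma(X)^{w+1}\bigr)=\Ext^{w-k,w}_{E_*E}(E_*,E_*X).$$
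\item The image of $\pi_{k,s}\one\to\pi_k\Sph_E$ consists of the classes of $E$-based Adams filtration at least $s$.
\end{enumerate}
In each positive stem, the $\Ext$ groups of the sphere are finite and almost all zero. So (1) shows that $\pi_{k,s}\one$ is finite for $k>0$. For $E=H\FF_2$, Adams's vanishing theorem \cite{adper} also gives a constant $c$ such that
\begin{equation}\label{adamsline}
\pi_{k,s}\one=0,\qquad k>0,\quad s>k/2+c.
\end{equation}

We say that $Q\in\mathcal S$ has \emph{slope} $\varepsilon>0$ if there is a constant $c$ such that $\pi_{k,s}Q=0$ whenever $s>\varepsilon k+c$. This property is preserved by finite limits. The sphere does not have it, but some finite spectra do, for arbitrarily small $\varepsilon$.

\begin{thm}[Mitchell, J. Smith]\label{smith}
For every $\varepsilon>0$ there are a non-zero finite $p$-local spectrum $Y$ and a constant $c$ such that
$$\Ext^{s,t}_{E_*E}(E_*,E_*Y)=0,\qquad s>\varepsilon(t-s)+c.$$
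If $E=MU_{(p)}$, then $Y$ can be taken with only even cells.
\end{thm}

For $H\FF_p$, one takes a complex whose cohomology is free over the subalgebra $A(n)$ of the Steenrod algebra, with $n$ large \cite{mit}. For $MU_{(p)}$, one takes a summand of a smash power of a complex projective space whose cohomology is free over the even analogue of $A(n)$, and applies the algebraic Novikov spectral sequence. See \cite[Chapters 6 and 8, Appendix C]{rav} and \cite{hps}.

\begin{prop}\label{approx}
Let $\varepsilon$ and $Y$ be as in Theorem \ref{smith}, and let $F$ be a finite $p$-local ring whose type is at least that of $Y$. There are an object $P\in\mathcal S$ of slope $\varepsilon$, a map $\one\to P$, and a map $|P|\to F\otimes\Sph_E$ under $\Sph_E$.
\end{prop}

\begin{proof}
Let $W=\End(Y)$, and let $u\colon I\to\Sph_{(p)}$ be the fibre of its unit. Since $Y$ is a $W$-module, $u\otimes Y$ is null. The finite $p$-local spectra $X$ such that $u^{\otimes n}\otimes X$ is null for some $n$ form a thick subcategory. By the thick subcategory theorem \cite{hs}, it contains $F$. Hence the unit of $F$ factors through the cofibre $C$ of $u^{\otimes n}$ for some $n\geq1$.

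The $n^{\text{th}}$ tensor power of the arrow $\Sph_{(p)}\to W$ is a cube $U\mapsto W^{\otimes U}$, indexed by the subsets $U\subset\{1,\dots,n\}$. Its total fibre is $I^{\otimes n}$, so its limit over non-empty subsets is $C$. Put
$$P=\lim_{U\neq\varnothing}\Gamma(W^{\otimes U}).$$
This object receives a map from $\one$, and $|P|=C\otimes\Sph_E$. For $U\neq\varnothing$, the comodule $E_*(W^{\otimes U})$ has a finite filtration whose quotients are shifts of $E_*Y$. By fact (1), $\Gamma(W^{\otimes U})$ has slope $\varepsilon$, and therefore so does $P$.
\end{proof}

\section{Cones with corks}

Let $\mathcal C$ be a symmetric monoidal category, let $a\colon L\to\one$ be a map with $L$ invertible, and put $V=\Sigma L$. In this section filtrations are increasing. We write $X\langle m\rangle$ for the filtered object which is $X$ from stage $m$ on and zero before.

Define a filtered algebra $J=J(a)$ by the push-out
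$$\xymatrix{\Free(L\langle1\rangle)\ar[r]^-{a}\ar[d]_{0}&\one\ar[d]\\ \one\ar[r]&J}$$
of filtered algebras. Its colimit $T=T(a)$ is the initial algebra equipped with a null-homotopy of $L\to\one\to T$. We call $J$ the \emph{cork filtration} of $T$. The construction commutes with symmetric monoidal functors.

Here is the picture for $\alpha\colon S^k\to\Sph$. A point of $J_m(\alpha)$ is a string of at most $m$ corks, each labelled by a point of $S^k$ and a length in $[0,1]$. A cork of length $0$ is erased, and the rest of the string is multiplied by $\alpha$. A string containing a cork of length $1$ is the base point. So the $m^{\text{th}}$ step attaches a cube $[0,1]^m$ along its negative faces, as in \cite[\S4]{mt}, except that its positive faces are now collapsed.

\begin{prop}\label{graded}
We have $J_m=0$ for $m<0$, and $\gr J$ is the free algebra on $V$ in grading $1$. In particular $J_0=\one$, $J_1=\one/a$, and $J_m/J_{m-1}=V^{\otimes m}$.
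\end{prop}

\begin{proof}
Filtered objects that vanish at negative stages are closed under colimits and tensor products. The functor $\gr$ is symmetric monoidal, and it takes both maps out of $\Free(L\langle1\rangle)$ to the augmentation. The free algebra functor preserves push-outs.
\end{proof}

The null-homotopy of $a$ in $J$ gives two null-homotopies of $a$ in $J\otimes J$, one from each factor. Their difference is a map $\delta\colon V\langle1\rangle\to J\otimes J$.

\begin{prop}\label{resolution}
The map $\delta$ and the multiplication form a cofibre sequence of $J$-bimodules
$$J\otimes V\langle1\rangle\otimes J\To J\otimes J\To J.$$
\end{prop}

\begin{proof}
Multiplication identifies the two null-homotopies, so the composite is null. All three filtrations are bounded below, hence we may pass to associated graded objects. There $\delta$ is the difference of the two inclusions of $V$. In grading $m$, the first map goes from a sum of $m$ copies of $V^{\otimes m}$ to a sum of $m+1$ copies. It sends the $i^{\text{th}}$ copy to the difference of two consecutive ones. The second map is the fold map. This is a split cofibre sequence.
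\end{proof}

Taking bimodule maps into $J$, we obtain a fibre sequence of filtered objects
\begin{equation}\label{fibre}
Z(J)\To J\stackrel{D}{\To}V^{-1}\langle-1\rangle\otimes J.
\end{equation}
On associated graded objects, $D$ is the commutator with the generator. Let $\kappa\in\pi_0\End(\one)$ be the symmetry of $V\otimes V$. The cyclic permutation of $V^{\otimes(m+1)}$ is $\kappa^m$, and $\kappa^2=1$. This gives the following description of the filtered $E_2$-algebra $Z=Z(J)$.

\begin{cor}\label{centre}
The formation of $Z$ commutes with symmetric monoidal functors. Its colimit is $Z(T)$, and $\gr Z=Z(\gr J)$. We have $Z_m=0$ for $m<-1$ and $\gr_{-1}Z=\Sigma^{-1}V^{-1}$. For $m\geq0$ there is a fibre sequence
$$\gr_mZ\To V^{\otimes m}\xrightarrow{\pm(1-\kappa^m)}V^{\otimes m},$$
whose first map is induced by $Z\to J$.
\end{cor}

From now on $\alpha\in\pi_k\Sph$ with $k\geq0$. We put $d=k+1$, $J=J(\alpha)$ and $T=T(\alpha)$. The cellular chain complex of $T$ is the free differential graded algebra $\ZZ[x]$ on a generator of degree $d$. The differential is zero if $k>0$, and it takes $x$ to $\alpha$ if $k=0$.

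Let $F$ be an $E_2$-ring and let $N>0$ be even. We call a class in $\pi_{Nd}(Z(T)\otimes F)$ \emph{monic of order $N$} if its image in $\pi_{Nd}(T\otimes F)$ comes from a class in $\pi_{Nd}(J_N\otimes F)$ that projects to the unit of $S^{Nd}\otimes F$. Products of monic classes are monic.

\begin{prop}\label{divide}
If $Z(T)\otimes F$ has a monic class of order $N$, then $J_{4N-1}\otimes F$ is a ring in which $\alpha=0$. Its unit is induced by $J_0\to J_{4N-1}$ and the unit of $F$.
\end{prop}

\begin{proof}
Put $\Lambda=T\otimes F$. By \eqref{centres}, the monic class gives a bimodule map $z\colon\Sigma^{Nd}\Lambda\to\Lambda$ of even degree. By Proposition \ref{fourth}, $\Lambda/z^4$ is an algebra in bimodules. It is therefore a ring, and the projection $\Lambda\to\Lambda/z^4$ is a ring map. In particular $\alpha=0$ in $\Lambda/z^4$.

As a map of spectra, $z^4$ is multiplication by a class that comes from $J_{4N}\otimes F$ and projects to the unit of $S^{4Nd}\otimes F$. So it raises the cork filtration by $4N$, and it induces equivalences
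$$\Sigma^{4Nd}\gr_mJ\otimes F\simeq\gr_{m+4N}J\otimes F,\qquad m\geq0.$$
Hence the composite $J_{4N-1}\otimes F\to\Lambda\to\Lambda/z^4$ is an equivalence.
\end{proof}

\section{Monic central classes}

The next result is the heart of the paper. We return to the notation of Section 2.

\begin{prop}\label{periodicity}
Suppose that $\alpha$ has $E$-based Adams filtration at least $2$. Let $\one\to P$ be a map in $\mathcal S$, and let $j_0\geq1$ be such that
\begin{equation}\label{vanishing}
\pi_{jd,j}P=0=\pi_{jd-1,j+1}P,\qquad j>j_0.
\end{equation}
Let $F$ be an $E_2$-ring with a map of spectra $|P|\to F$ that takes the image of $1$ to $1$. Then $Z(T)\otimes F$ has a monic class.
\end{prop}

Condition \eqref{vanishing} holds for some $j_0$ whenever $P$ has slope $\varepsilon<1/d$.

\begin{proof}
Lift $\alpha$ to a map $\hat\alpha\colon S^{k,2}\to\one$ in $\mathcal S$, and apply Section 3 to it. Here $V=S^{d,1}$, so each cork carries one unit of Adams filtration. Let $\hat Z$ be the centre of $J(\hat\alpha)$. Its realization is $Z(J)\otimes\Sph_E$. By Corollary \ref{centre}, the identity of $V^{\otimes2}$ lifts to a map
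$$y\colon V^{\otimes2}\To\gr_2\hat Z.$$

Given $Q\in\mathcal S$ and $M,j\geq1$, put
$$G_j^M(Q)=[\Sigma^{-1}V^{\otimes2M},\gr_{2M-j}\hat Z\otimes Q].$$
We have $V^{\otimes j}=S^{jd,j}$ and $\Sigma^{-1}V^{\otimes j}=S^{jd-1,j+1}$. So, by Corollary \ref{centre}, this group is an extension of a subgroup of $\pi_{jd-1,j+1}Q$ by a quotient of $\pi_{jd,j}Q$.

We claim that $G_j^M(\one)$ is always a torsion group. If $jd\geq2$, both stems are positive and the group is finite. Otherwise $j=d=1$. Then $\kappa=-1$, and $\gr_{2M-1}\hat Z$ is the fibre of $\pm2$ on $V^{\otimes(2M-1)}$. Hence the group is annihilated by $4$.

Now consider the spectral sequence of the filtered algebra $\hat Z$. It is multiplicative, and its first page is $\pi_{*,*}\gr\hat Z$. This page is graded commutative because $\gr\hat Z$ is an $E_2$-algebra. The class $y$ lies in an even stem, so it is central. Suppose that $y^M$ survives to the $j^{\text{th}}$ page. Then $d_j(y^M)$ lies in a subquotient of $G_j^M(\one)$, so it has some finite order $r$. By the Leibniz rule,
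$$d_j(y^{Mr})=r\,y^{M(r-1)}d_j(y^M)=0.$$
Applying this for $j=1,\dots,j_0$, we find an $M\geq1$ such that $y^M$ lifts to a map
$$V^{\otimes2M}\To\hat Z_{2M}/\hat Z_{2M-j_0-1}.$$

Compose this map with $\one\to P$. The obstruction to lifting the composite to $\hat Z_{2M}\otimes P$ lies in
$$[\Sigma^{-1}V^{\otimes2M},\hat Z_{2M-j_0-1}\otimes P].$$
The filtration of $\hat Z$ is bounded below. Hence this group has a finite filtration by subquotients of the groups $G_j^M(P)$ with $j>j_0$, and these vanish by \eqref{vanishing}. We thus obtain a map $V^{\otimes2M}\to\hat Z_{2M}\otimes P$ that lifts $y^M\otimes1$.

Its realization is a class in $\pi_{2Md}(Z(J)_{2M}\otimes|P|)$. The image of this class in $J_{2M}\otimes F$ projects to the unit of $S^{2Md}\otimes F$. Therefore its image in $Z(T)\otimes F$ is monic of order $2M$.
\end{proof}

An odd prime has Adams filtration $1$, so it needs a separate argument.

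\begin{prop}\label{odd}
Let $p$ be an odd prime, and let $\alpha\in\pi_0\Sph$ be a non-zero multiple of $p$. Then $Z(T)\otimes\Sph_{(p)}$ has a monic class of order $2p$.
\end{prop}

\begin{proof}
We localize everything at $p$. Since $\pi_1J_1=0$, there is a class $y\in\pi_2J_2$ of degree one on the top cell. By \eqref{fibre}, a class $b\in\pi_nT$ lifts to $Z(T)$ if and only if $D(b)\in\pi_{n+1}T$ is zero. Here $D(b)$ is the image of $\delta\in\pi_1(T\otimes T)$ under the map $s\otimes t\mapsto sbt$.

The spectrum $T\otimes T\otimes T$ carries three null-homotopies of $\alpha$. Their differences satisfy $\delta_{13}=\delta_{12}+\delta_{23}$. Let $b$ and $b'$ be classes of even degree. Applying the map $s\otimes t\otimes t'\mapsto sbtb't'$ to this equation, we get
$$D(bb')=D(b)b'+bD(b').$$

The homology of $T$ is concentrated in even degrees, and $\pi_1\Sph_{(p)}=\pi_2\Sph_{(p)}=0$. By the Atiyah--Hirzebruch spectral sequence, $\pi_3\Sph_{(p)}\to\pi_3T$ is surjective. So $D(y)$ comes from the sphere. It therefore commutes with $y$, and it is annihilated by $p$ because $\pi_3\Sph=\ZZ/24$. We conclude that
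$$D(y^p)=p\,y^{p-1}D(y)=0.$$
Any lift of $y^p$ to $Z(T)$ is monic of order $2p$.
\end{proof}

\section{Finite quotients}

We start by recalling the two obstructions. For $k$ odd, let $e(\alpha)\in\QQ/\ZZ$ be Adams's complex $e$-invariant \cite{adj}. For $k>0$ even, put $e(\alpha)=0$. By the Hattori--Stong theorem, a class of positive degree has $e(\alpha)=0$ if and only if its $MU$-based Adams filtration is at least $2$.

We say that $\alpha$ has \emph{Hopf invariant one at $p$} if some Steenrod square $(p=2)$ or reduced power ($p$ odd) of positive degree acts non-trivially on $H^*(\Sph/\alpha;\FF_p)$. A class of positive degree has $H\FF_p$-based Adams filtration at least $2$ if and only if it is not of Hopf invariant one at $p$. By \cite{adhopf,liu}, the classes of Hopf invariant one at $2$ are the odd multiples of $2$, $\eta$, $\nu$ and $\sigma$. At an odd prime they are the classes in $\pi_{2p-3}\Sph$ with non-zero $p$-primary component.

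The following result uses the classical arguments with the Chern character and the Cartan formula.

\begin{prop}\label{necessary}
Suppose that $\alpha$ kills a finite spectrum $X$.
\begin{enumerate}
\item If $k>0$ and $H_*(X;\QQ)\neq0$, then $e(\alpha)=0$.
\item If $H_*(X;\FF_p)\neq0$, then $\alpha$ is not of Hopf invariant one at $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $C=\Sph/\alpha$. A null-homotopy of $\alpha\otimes X$ gives a retraction $\rho\colon C\otimes X\to X$ of the inclusion of the bottom cell.

(1) We may assume that $k$ is odd. There is a class $\xi\in K_0(C)$ with Chern character $x+\lambda\cdot1$, where $x$ generates $H_d(C;\ZZ)$ and $\lambda\in\QQ$ represents $\pm e(\alpha)$. The operator $\rho_*(\xi\otimes-)$ acts on the non-zero lattice $(K_0(X)\oplus K_1(X))/\text{torsion}$. Under the Chern character it becomes $\lambda+\rho_*(x\otimes-)$. The second summand raises degrees in $H_*(X;\QQ)$, so it is nilpotent. Thus $\lambda$ is a rational eigenvalue of an integer matrix, hence an integer.

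(2) We use cohomology with coefficients in $\FF_p$, and write $\theta^i$ for $Sq^i$ or $P^i$. Suppose that $\theta^i(1)\in H^d(C)$ is non-zero. Let $b$ be the lowest degree with $H^b(X)\neq0$, and pick a non-zero $u\in H^b(X)$. Iterating $\rho$, we get retractions $\rho_m\colon C^{\otimes m}\otimes X\to X$. For degree reasons, $\rho_m^*u=1^{\otimes m}\otimes u$. By the Cartan formula, the component of $\theta^{mi}\rho_m^*u$ in $H^{md}(C^{\otimes m})\otimes H^b(X)$ is
$$\theta^i(1)^{\otimes m}\otimes u\neq0.$$
So $\theta^{mi}u\neq0$ for all $m\geq1$, which is impossible since $X$ is finite.
\end{proof}

We can now show that there are no further obstructions.

\begin{thm}\label{skeleta}
Let $\alpha\in\pi_k\Sph$. The following statements are equivalent.
\begin{enumerate}
\item For some $m\geq1$, the spectrum $J_m(\alpha)$ is an $A_\infty$-ring whose unit is the inclusion of the bottom cell.
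\item Either $k>0$ and $e(\alpha)=0$, or $k=0$ and $\alpha\not\equiv2\bmod4$.
\end{enumerate}
If $k>0$, they are also equivalent to:
\begin{enumerate}
\item[(3)] The class $\alpha$ kills a finite spectrum with non-zero rational homology.
\end{enumerate}
\end{thm}

\begin{proof}
If (1) holds, then $\alpha$ kills $J_m$, since it vanishes in $\pi_kJ_m$. For $k>0$ we have $H_0(J_m;\QQ)\neq0$, so (3) holds, and (3) implies (2) by Proposition \ref{necessary}. For $k=0$ and $\alpha$ even we have $H_0(J_m;\FF_2)\neq0$. The same proposition then excludes $\alpha\equiv2\bmod4$.

Assume (2). If $\alpha=0$, then $J_1$ is a trivial square-zero extension of $\Sph$, so suppose that $\alpha\neq0$. For $N>0$ even, consider the Hurewicz homomorphism
$$h_N\colon\pi_{Nd}Z(T)\To H_{Nd}(T;\ZZ).$$
Its source is finitely generated by \eqref{fibre}, and its target is generated by $x^N$. We claim that for each prime $p$ there is an even $N_p$ such that $h_N$ is surjective at $p$ for all multiples $N$ of $N_p$, and that $N_p=2$ will do for almost all $p$. Since powers of monic classes are monic, a single monic class with coefficients in $\Sph_{(p)}$ or in the $p$-complete sphere gives such an $N_p$. There are five cases.
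\begin{itemize}
\item Let $k>0$, and let $p$ be prime to the order of $\alpha$. Then $T_{(p)}$ is the free algebra on $x$, and $x^2$ lifts to its centre. We take $N_p=2$.
\item Let $k>0$, and let $p$ divide the order of $\alpha$. Take $E=MU_{(p)}$ and $\varepsilon<1/d$. The spectrum $Y$ of Theorem \ref{smith} has only even cells, so it has type $0$. Proposition \ref{approx} applies to $F=\Sph_{(p)}$, and then Proposition \ref{periodicity} gives a monic class.
\item Let $k=0$, and let $p$ be prime to $\alpha$. The target of $h_N$ vanishes at $p$. We take $N_p=2$.
\item Let $k=0$, and let $p$ be an odd prime dividing $\alpha$. We use Proposition \ref{odd}.
\item Let $k=0$, let $p=2$, and let $4$ divide $\alpha$. Take $E=H\FF_2$, $P=\one$, and $F$ the $2$-complete sphere. Condition \eqref{vanishing} follows from \eqref{adamsline}, so Proposition \ref{periodicity} gives a monic class.
\end{itemize}

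It follows that $h_N$ is surjective for some $N$. Choose $z\in\pi_{Nd}Z(T)$ with $h_N(z)=x^N$. Its image in $\pi_{Nd}T$ comes from the skeleton $J_N$. If $k>0$, such a lift has degree $1$ on the top cell. If $k=0$, this degree is $1$ modulo $\alpha$. We can then make it $1$ by adding a multiple of the attaching map of the next cell, which is null in $T$. So $z$ is monic, and Proposition \ref{divide} with $F=\Sph$ shows that $J_{4N-1}$ is a ring.
\end{proof}

\begin{thm}\label{hopf}
Let $p$ be a prime and $\alpha\in\pi_k\Sph$. The following statements are equivalent.
\begin{enumerate}
\item The class $\alpha$ vanishes in a finite connective $A_\infty$-ring $A$ with $H_*(A;\FF_p)\neq0$.
\item The class $\alpha$ kills a finite spectrum $X$ with $H_*(X;\FF_p)\neq0$.
\item The class $\alpha$ is not of Hopf invariant one at $p$, and it is divisible by $p$ if $k=0$.
\end{enumerate}
In this case $A$ can be chosen so that $\pi_0A$ is a cyclic $p$-group.
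\end{thm}

\begin{proof}
Clearly (1) implies (2). An integer prime to $p$ acts invertibly on $H_*(X;\FF_p)$, so (2) implies (3) by Proposition \ref{necessary}.

Assume (3). If $k=0$, then $\alpha$ is a multiple of $q$, where $q=p$ for $p$ odd and $q=4$ for $p=2$. By Theorem \ref{skeleta} we can take $A=J_m(q)$ for some $m\geq1$.

If $k>0$, then $\alpha$ has Adams filtration at least $2$ for $E=H\FF_p$. Choose $\varepsilon<1/d$, and let $Y$ be as in Theorem \ref{smith}. Burklund proved that for every $h$ there is a generalized Moore spectrum $\Sph/(p^{i_0},\dots,v_{h-1}^{i_{h-1}})$ of type $h$ which is an $E_2$-ring \cite[Theorem 1.3]{bur}. Let $F$ be one with $h\geq1$ and $h$ at least the type of $Y$. It is finite and connective, $\pi_0F$ is a non-zero cyclic $p$-group, and $F\otimes\Sph_E=F$. By Propositions \ref{approx} and \ref{periodicity}, $Z(T)\otimes F$ has a monic class, of order $N$ say. By Proposition \ref{divide}, $A=J_{4N-1}\otimes F$ is a ring in which $\alpha=0$. It is finite and connective, and $\pi_0A=\pi_0F$.
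\end{proof}

A tensor product of finite connective rings is again one, and its $\pi_0$ is the tensor product of the rings of components. Since the positive stems are finite, the two theorems have the following consequence.

\begin{cor}
Let $n\geq1$.
\begin{enumerate}
\item There is a finite connective $A_\infty$-ring with torsion-free homology and $\pi_0=\ZZ$ in which every class $\alpha\in\pi_k\Sph$ with $0<k\leq n$ and $e(\alpha)=0$ vanishes.
\item For every odd prime $p$ there is a finite connective $A_\infty$-ring $A$ with $\pi_0A=\FF_p$ such that $\pi_k\Sph\to\pi_kA$ is zero for $0<k\leq n$, $k\neq2p-3$.
\item There is a finite connective $A_\infty$-ring $A$ with $\pi_0A=\ZZ/4$ such that, for $0<k\leq n$, the image of $\pi_k\Sph\to\pi_kA$ is $\ZZ/2$ if $k=1,3,7$ and zero otherwise. No finite $A_\infty$-ring has $\pi_0=\FF_2$.
\end{enumerate}
\end{cor}

For (3), note that $2$, $\eta$, $\nu$ and $\sigma$ survive in each factor and in the tensor product, by Proposition \ref{necessary}.

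\begin{rem}
In positive degrees, our proof gives no useful bound for the number $m$ of corks in Theorem \ref{skeleta}. In particular, it does not decide for which classes $m=1$ is enough. Burklund's theorem \cite{bur} supplies a family of powers for which it is.
\end{rem}

\end{document}
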